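\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\I{\mathcal{I}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Long Time Behavior of the Critical Patlak-Keller-Segel Model\\ without Radial Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of the Patlak-Keller-Segel model with diffusion exponent $m=2-2/d$, $d\ge3$, for all bounded initial data with finite second moment and at most critical mass. No symmetry is assumed. At the critical mass, a solution converges to a stationary state if and only if its $d$-th moment is finite, and the convergence is exponential for compactly supported data. Otherwise the solution spreads while keeping the shape of a stationary state, and we find the exact asymptotics of its radius. For every subcritical mass we prove convergence to the self-similar solution with the optimal rate. The proofs combine an energy-dissipation inequality with a loss term for distant mass, and weighted estimates which follow that mass.
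\end{abstract}

\section{Introduction}
The Patlak-Keller-Segel (PKS) model describes cells drifting up the gradient of a chemical which they produce. We consider it in dimension $d\ge3$, with the exponent $m=2-2/d$ for which diffusion and aggregation scale alike:
\begin{equation}\label{pks}
u_t=\Delta u^m-\nabla\cdot(u\nabla\phi),\qquad \phi=\Gamma*u,\qquad
u(\cdot,0)=u_0\in L^1_+(\R^d;(1+|x|^2)dx)\cap L^\infty(\R^d).
\end{equation}
Here $\Gamma(x)=|x|^{2-d}/((d-2)\sigma_d)$ and $\sigma_d=|\mathbb S^{d-1}|$. The equation is invariant under $u\mapsto\rho^du(\rho x,\rho^dt)$, and it preserves the mass $M>0$ and the center of mass $\bar x$. Blanchet, Carrillo and Lauren\c cot \cite{bcl} found a critical mass $M_c$ such that the free energy satisfies
\begin{equation}\label{hls}
\F(u):=\int\Big(\frac{u^m}{m-1}-\frac12u\phi\Big)dx\ \ge\ \Big(1-\big(M/M_c\big)^{2/d}\Big)\int\frac{u^m}{m-1}\,dx .
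\end{equation}
Solutions are global if $M\le M_c$, and may blow up if $M>M_c$. We are interested in the behavior of the global ones.

\medskip
$\circ$~\textit{Critical case:}

For $M=M_c$ the zeros of $\F$ are the translates of the stationary states $U_R=R^{-d}U(\cdot/R)$, where $U$ is radially decreasing with support $\overline{B_1}$. It was left open in \cite{bcl} whether the second moment and the $L^m$ norm of a solution stay bounded. Yao \cite{y} ruled out blow-up in infinite time for continuous data. She also proved that radial, compactly supported solutions converge to some $U_R$, without a rate. Her confinement argument is a comparison principle for radial mass functions. Carrillo, Hittmeir, Volzone and Yao \cite{chvy} proved that all stationary states are radial up to translation, and named the lack of mass confinement as the obstacle to non-radial convergence results in $d\ge3$. In the planar model with linear diffusion, the non-radial critical dynamics was recently determined by Buseghin and Collot \cite{bc}: every solution with finite second moment concentrates.

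We show that in $d\ge3$ the outcome is decided by the $d$-th moment. The mechanism is as follows. Let
\[
\beta:=dM_c/\sigma_d,\qquad m_2:=\int|y|^2U(y)\,dy .
\]
Mass starting at a large distance $r$ falls into the core at about time $r^d/\beta$. While an amount $\epsilon$ is still missing, the core is slightly subcritical and its radius grows according to $m_2(R^d)'\approx\beta\epsilon$. Section 3.2 makes this rigorous. To our knowledge the resulting dichotomy is new even for radial solutions.

\medskip
$\circ$~\textit{Subcritical case:}

For $M<M_c$ we use the variables
\begin{equation}\label{resc}
\mu(y,\tau)=(1+t)\,u(\bar x+(1+t)^{1/d}y,t),\qquad\tau=\ln(1+t),
\end{equation}
in which \eqref{pks} acquires the confining potential $|y|^2/2d$. By \cite{bcl}, $\F(\mu)+\int|y|^2\mu/2d$ has a radially decreasing, compactly supported minimizer $\mu_M$ of mass $M$. It generates the self-similar solution $u_M(x,t)=(1+t)^{-1}\mu_M((1+t)^{-1/d}x)$. Yao \cite{y} proved convergence to $u_M$ with a rate for radial, compactly supported data, and without a rate for non-radial, compactly supported data of small mass. See also \cite{be} for small data. The symmetry theorem of \cite{chvy} yields qualitative convergence for all $M<M_c$ by a standard argument (Proposition \ref{blowdown}), which we do not claim as new.

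Our contribution here is the optimal rate for all $M<M_c$. Such a rate is known in the plane with linear diffusion \cite{cd}, by a linearization which the free boundary obstructs in our setting. For recent rates with degenerate diffusion in one dimension, see \cite{de}.

\medskip
\emph{Outline of the Paper.} Section 2 compares the free energy with its dissipation near $U$ and near $\mu_M$. Section 3 applies these inequalities to the evolution, first for critical and then for subcritical mass.

\subsection{Summary of Results}
We write $W_2$ for the $2$-Wasserstein distance between two densities of the same mass, normalized to be probability measures.

\begin{theorem}\label{T1}
Let $u$ solve \eqref{pks} with $M=M_c$, and define $R(t)$ by $\int|x-\bar x|^2u(x,t)\,dx=m_2R(t)^2$. Then $R$ is nondecreasing, and
\begin{equation}\label{shape}
R(t)^d\,u(\bar x+R(t)\,\cdot\,,t)\to U\quad\text{in }L^1((1+|y|^2)dy)\cap L^\infty\quad\text{as }t\to\infty.
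\end{equation}
Moreover, the following alternative holds.
\begin{itemize}
\item If $\int|x|^du_0<\infty$, then $R(t)\to R_\infty<\infty$, and $u(t)\to u_\infty:=U_{R_\infty}(\cdot-\bar x)$ in $L^1\cap L^\infty$. If $\int|x|^ku_0<\infty$ for some $k>d$, then $W_2(u(t),u_\infty)=O(t^{-(k-d)/(2d)})$. If $u_0$ has compact support, then the supports of $u(t)$ stay bounded, and the convergence is exponential in $W_2$ and in $L^\infty$.
\item If $\int|x|^du_0=\infty$, then $R(t)\to\infty$, so that $\|u(t)\|_\infty\to0$, and
\begin{equation}\label{law}
\lim_{t\to\infty}\ \frac{1}{m_2R(t)^d}\int\min\{|x-\bar x|^d,\beta t\}\,u_0(x)\,dx=1 .
\end{equation}
\end{itemize}
(Proposition \ref{profile}, Theorems \ref{dich} and \ref{rates}.)
\end{theorem}

For example, suppose $\int_{|x|>r}u_0$ is comparable to $r^{-k}$ for large $r$. Then $R(t)$ is comparable to $t^{(d-k)/d^2}$ if $2<k<d$, and to $(\ln t)^{1/d}$ if $k=d$. In particular both possibilities for the second moment left open in \cite{bcl} occur.

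\begin{theorem}\label{T2}
Let $u$ solve \eqref{pks} with $0<M<M_c$. Then, in the original variables,
\[
W_2\big(u(t),u_M(\cdot-\bar x,t)\big)\to0\qquad\text{and}\qquad t\,\|u(t)-u_M(\cdot-\bar x,t)\|_\infty=O(t^{-\gamma})
\]
for some $\gamma>0$. If $\int|x|^ku_0<\infty$ for some $k>2$, then the first quantity is $O(t^{-\gamma})$ as well. (Theorem \ref{sub}.)
\end{theorem}

Consequently $W_2(u(t),u_M(t))\to|\bar x|$. In self-similar variables centered at the origin, the distance to $\mu_M$ is therefore $(|\bar x|+o(1))e^{-\tau/d}$. In this sense the rate is optimal.

\section{Energy and Dissipation near a Stationary Profile}
This section is static and treats two cases together. For $\kappa=0$ let $\bar u=U$, and for $\kappa=1$ let $\bar u=\mu_M$. We consider bounded densities $u\ge0$ with the mass $M$ of $\bar u$, finite second moment and $u^m\in H^1_{loc}$. Set
\[
\E_\kappa(u)=\F(u)+\frac{\kappa}{2d}\int|x|^2u,\qquad
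j=\nabla u^m-u\nabla\Big(\phi-\frac{\kappa|x|^2}{2d}\Big),\qquad
\I_\kappa(u)=\int_{\{u>0\}}\frac{|j|^2}{u}.
\]
We abbreviate $E=\E_\kappa(u)-\E_\kappa(\bar u)\ge0$ and $\I=\I_\kappa(u)$, and assume $\I<\infty$. We say that $u$ is \emph{close to} $\bar u$ if $\|u-\bar u\|_1+\|u-\bar u\|_\infty$ is small enough, depending on the parameters of the statement at hand.

Let $q=1/(m-1)=d/(d-2)$ and $\Pi(s)=(s_+/(q+1))^{q+1}$. The pressure $p=\frac m{m-1}u^{m-1}$ satisfies $u=\Pi'(p)$ and $u^m=\Pi(p)$. The Euler--Lagrange equation of the profile is
\[
\bar u=\Pi'(\bar\psi),\qquad\bar\psi=\bar\phi-\kappa|x|^2/2d-\bar\lambda,\qquad\bar\phi=\Gamma*\bar u .
\]
With $r=|x|$, we have $\bar\psi'(r)<0$ for $r>0$, and $\bar\psi(r_0)=0$ at the radius $r_0$ of the support. The weight $H:=\Pi''(\bar\psi)$ is comparable to $(r_0-r)_+^{q-1}$, and $\bar u=H\bar\psi/q$. For $\kappa=0$ we have $r_0=1$ and $\bar\lambda=\bar\phi(1)$, so that $d(d-2)\bar\lambda=\beta$.

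Given $u$, define
\[
\psi=\phi-\kappa|x|^2/2d-\lambda,\qquad w=p-\psi,\qquad v=\Pi'(\psi),
\]
where the constant $\lambda$ is fixed by $\int_{B_{r_0/2}}w=0$. If $u$ is close to $\bar u$, then $\lambda-\bar\lambda$ is small, and $\phi-\bar\phi$ is small in $W^{1,\infty}\cap\dot H^1$. In particular $\psi<0$ outside $B_{2r_0}$. Finally put
\[
e=\int_p^\psi(\psi-s)\Pi''(s)\,ds=\frac{u^m}{m-1}-u\psi+\Pi(\psi),\qquad N=\int_p^\psi(\psi-s)\Pi'(s)\,ds .
\]
These satisfy
\begin{equation}\label{ptw}
0\le N\le(p+|\psi|)e,\qquad uw^2\le2(p+|\psi|)e,\qquad(u-v)^2\le Ce .
\end{equation}
The first inequality follows from $\Pi'(s)=s_+\Pi''(s)/q$. For the second, if $\psi\ge p$ then $e\ge\Pi''(p)w^2/2$. If $\psi<p$, then $e\ge w(u-v)/2$ because $\Pi''$ is nondecreasing, and $u-v\ge uw/(p+|\psi|)$. The third follows from $e=\int_p^\psi(\Pi'(s)-\Pi'(p))\,ds$, since $\Pi''$ is bounded between $p$ and $\psi$.

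\begin{lemma}[Local entropy estimate]\label{local}
Let $K>r_0$ and let $u$ be close to $\bar u$. For every Lipschitz function $0\le\chi(r)\le1$ supported in $[r_0/4,2K]$,
\begin{equation}\label{hardy}
\int\chi e\le C_K\int N(\chi')_++C_K\Big(\I\int\chi uw^2\Big)^{1/2}.
\end{equation}
Moreover $\int_{B_K}e\le C_K\I$.
\end{lemma}

\begin{proof}
$N$ is a $C^1$ function of $(u^m,\psi)$, with partial derivatives $w$ and $\Pi(\psi)-u^m$. Since $e=\Pi(\psi)-u^m+uw$ and $j=\nabla u^m-u\nabla\psi$, we get
\[
\nabla N=w\,j+e\,\nabla\psi .
\]
Take $X=\chi(r)x/r^d$. Then $\nabla\cdot X=\chi'r^{1-d}$, and $-X\cdot\nabla\psi\ge c_K\chi$ because $\bar\psi'<0$. Hence
\[
c_K\int\chi e\le\int N\,\nabla\cdot X+\int w\,j\cdot X,
\]
and \eqref{hardy} follows from $N\ge0$ and the Cauchy--Schwarz inequality.

On $B_{r_0/2}$ we have $u\ge c$, $j=u\nabla w$ and $N+e\le Cw^2$. Poincar\'e's inequality gives $\int_{B_{r_0/2}}(N+e)\le C\I$. Now choose $\chi=1$ on $[r_0/2,K]$ and nonincreasing beyond $K$. By \eqref{ptw} and \eqref{hardy}, $\int\chi e\le C_K\I+C_K(\I\int\chi e)^{1/2}$, which finishes the proof.
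\end{proof}

We next study the second variation. For $g$ supported in $B_{r_0}$ with $\int g=0$ and $\int g^2/H<\infty$, let
\[
Q(g)=\int\frac{g^2}{H}-\int g\,\Gamma*g .
\]
Part (i) below is essentially known: compare the Antonov--Lebovitz theorem on gaseous stars, and \cite{clls}. Part (ii) is the analogue of the spectral gap in \cite{cd}.

\begin{lemma}[Second variation]\label{spec}
(i) $Q\ge0$. Its null space is $\{0\}$ if $\kappa=1$. It is spanned by $\partial_1U,\dots,\partial_dU$ and $\nabla\cdot(xU)$ if $\kappa=0$.

(ii) Let $\kappa=1$, and let $w\in H^1_{loc}(B_{r_0})$ satisfy $\int(Hw^2+\bar u|\nabla w|^2)<\infty$. If $\int xg=0$ and $\int gw\ne0$, then
\[
\Big(\int gw\Big)^2<d\,Q(g)\int\bar u|\nabla w|^2 .
\]
\end{lemma}

\begin{proof}
Split $g=g_0+g_\perp$ and $w=w_0+w_\perp$ into a radial part and a part with zero spherical means. All the quadratic expressions split accordingly.

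\emph{Radial part.} Let $G(r)=\int_{B_r}g_0$ and $S(r)=\sigma_dr^{d-1}$. Then $Q(g_0)=\int_0^{r_0}\big(G'^2/(SH)-G^2/S\big)dr$. The positive function $G_*=rS\bar u$ satisfies $G_*'/(SH)=(d-2)\bar\psi+r\bar\psi'$. The derivative of this expression is $r\Delta\bar\psi=-r(\bar u+\kappa)$. Thus $-(G_*'/(SH))'-G_*/S=\kappa r$, and an integration by parts gives
\begin{equation}\label{rad}
Q(g_0)=\kappa\int_0^{r_0}\frac{G^2}{S\bar u}\,dr+\int_0^{r_0}\frac{G_*^2}{SH}\Big(\frac G{G_*}\Big)'^{\,2}dr .
\end{equation}
There are no boundary terms, since by Cauchy--Schwarz $G^2=o(r^d)$ at $0$ and $G^2=o((r_0-r)^q)$ at $r_0$.

\emph{Non-radial part.} Let $\zeta=\Gamma*g_\perp$. The function $y=|\bar\phi'|$ solves $-y''-\frac{d-1}ry'+\frac{d-1}{r^2}y=|\bar u'|$. Poincar\'e's inequality on spheres and an integration by parts give
\[
\int g_\perp\zeta=\int|\nabla\zeta|^2\ge\int\Big(\zeta_r^2+\frac{d-1}{r^2}\zeta^2\Big)=\int\frac{|\bar u'|}y\zeta^2+\int y^2\big(\partial_r(\zeta/y)\big)^2 .
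\]
By Cauchy--Schwarz, $\int g_\perp\zeta\le\int g_\perp^2\,y/|\bar u'|$, with equality only if $\zeta=a\cdot\nabla\bar\phi$ for some $a\in\R^d$. Since $1/H=(y+\kappa r/d)/|\bar u'|$, we obtain
\begin{equation}\label{nonrad}
Q(g_\perp)\ge\frac\kappa d\int\frac{r\,g_\perp^2}{|\bar u'|} .
\end{equation}
These formulas prove (i).

For (ii), write $\|w\|_*^2=\int\bar u|\nabla w|^2$. As above,
\[
\|w_\perp\|_*^2\ge\int\frac{|\bar u'|}rw_\perp^2+\int\bar u\,r^2\big(\partial_r(w_\perp/r)\big)^2 .
\]
So $\|w_\perp\|_*^2\ge\int|\bar u'|w_\perp^2/r$, with equality only for linear $w_\perp$. Also $\int g_0w_0=-\int Gw_0'\,dr$. In both integrations by parts the boundary terms vanish along suitable sequences of radii, by the integrability assumed on $w$. From \eqref{rad} and \eqref{nonrad},
\[
\Big|\int gw\Big|\le Q(g_0)^{1/2}\|w_0\|_*+\big(dQ(g_\perp)\big)^{1/2}\|w_\perp\|_*\le\big(dQ(g)\big)^{1/2}\|w\|_* .
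\]
Equality with a nonzero value would force $g_0=0$ and $w_\perp$ linear. But then $\int gw=0$, because $\int xg=0$.
\end{proof}

The next proposition passes to a dual functional and uses its nondegeneracy. This strategy is the one of stability estimates such as \cite{clls}.

\begin{proposition}[Energy-dissipation inequality]\label{edi}
Let $K>r_1>r_0$, and let $u$ be close to $\bar u$.
\begin{itemize}
\item[(a)] $\int_{r_1\le|x|\le K}u\le C\I$.
\item[(b)] If $\kappa=0$, $\delta>0$ and $K\ge K(\delta)$, then $\big|\F(u)-\bar\lambda\int_{|x|>K}u\big|\le\delta\int_{|x|>K}u+C\I$.
\item[(c)] If $\kappa=1$, then $E+\int e+\int_{|x|\ge r_1}|x|^2u\le C\I$.
\end{itemize}
The constants may depend on $r_1$, $K$ and $\delta$.
\end{proposition}

\begin{proof}
For $|x|\ge r_1$ we have $\psi\le-c$, hence $e\ge cu$. So (a) follows from Lemma \ref{local}.

On $\mathcal X=\dot H^1(\R^d)\times\R$ consider
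\[
J(\phi,\lambda)=\frac12\int|\nabla\phi|^2-\int_{B_{2r_0}}\Pi\Big(\phi-\frac{\kappa|x|^2}{2d}-\lambda\Big)-\lambda M .
\]
It is of class $C^2$, since $2<q+1<2d/(d-2)$. At the point $z=(\phi,\lambda)$ associated with $u$,
\begin{equation}\label{dual}
\E_\kappa(u)=\int e+J(z),\qquad J'(z)=\Big(u-v,\ \int(v-u)\Big).
\end{equation}
At $\bar z=(\bar\phi,\bar\lambda)$, the Hessian
\[
J''(\bar z)(\zeta,\nu)=\Big(-\Delta\zeta-H(\zeta-\nu),\ \int H(\zeta-\nu)\Big)
\]
is a compact perturbation of an isomorphism. An element of its kernel is determined by $g=H(\zeta-\nu)$, which satisfies $\int g=0$ and $Q(g)=0$. By Lemma \ref{spec}, the Hessian is invertible if $\kappa=1$. If $\kappa=0$, its kernel is the tangent space to the $C^1$ manifold of critical points $(\Gamma*U_\rho(\cdot-a),\rho^{2-d}\bar\lambda)$, on which $J=0$.

Let $z_0$ be a nearest point to $z$ on this manifold, or $z_0=\bar z$ if $\kappa=1$. Then $z-z_0$ is almost orthogonal to the kernel, and $J'(z)=J''(\bar z)(z-z_0)+o(\|z-z_0\|)$ as $z\to\bar z$. Therefore
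\begin{equation}\label{loj}
\|z-z_0\|\le C\|J'(z)\|,\qquad|J(z)-J(\bar z)|\le C\|z-z_0\|^2\le C\|J'(z)\|^2 .
\end{equation}
Take $K\ge2r_0$ and let $\epsilon=\int_{|x|>K}u$. By Sobolev's inequality, \eqref{ptw} and Lemma \ref{local},
\[
\|J'(z)\|^2\le C\|u-v\|_{2d/(d+2)}^2+C\|u-v\|_1^2\le C_K\I+C\epsilon^{1+2/d}.
\]
Hence
\begin{equation}\label{split}
\Big|E-\int_{|x|>K}e\Big|\le C_K\I+C\epsilon^{1+2/d}.
\end{equation}
If $\kappa=0$, then $e=u\,(qu^{m-1}+\lambda-\phi)$ outside $B_K$. The bracket is within $\delta/2$ of $\bar\lambda$ when $K$ is large and $u$ is close to $U$. This gives (b).

If $\kappa=1$, fix $K\ge2d\|\nabla\phi\|_\infty$ and a cutoff $\chi$ rising from $0$ to $1$ on $[K,2K]$. Testing $j$ with $\chi x$ gives
\[
\frac1{2d}\int\chi|x|^2u\le\Big(\I\int\chi|x|^2u\Big)^{1/2}+C\|u\|^{m-1}_{L^\infty(|x|>K)}\,\epsilon .
\]
By (a), $\epsilon\le C\I+K^{-2}\int\chi|x|^2u$, and the factor in front of $\epsilon$ is small. Thus $\int_{|x|>K}|x|^2u\le C\I$. Since $e\le C|x|^2u$ in that region, (c) follows from \eqref{split}.
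\end{proof}

For the optimal subcritical rate we need a better constant in (c).

\begin{proposition}\label{gap}
Let $\kappa=1$. There are $\Lambda>1/d$, $r_1>r_0$ and $C$ such that every $u$ close to $\bar u$ with $\int xu=0$ satisfies
\[
2\Lambda E\le\I+C\int(|x|-r_1)_+^2u .
\]
\end{proposition}

\begin{proof}
Otherwise there are centered $u_n\to\bar u$ in $L^1\cap L^\infty$ with
\[
2\Big(\frac1d+\frac1n\Big)E_n>\I_n+n\int\Big(|x|-r_0-\frac1n\Big)_+^2u_n .
\]
By Proposition \ref{edi}(c), $E_n\le C\I_n$. So $\iota_n:=\I_n^{1/2}>0$, and
\begin{equation}\label{contra}
\liminf\frac{E_n}{\iota_n^2}\ge\frac d2,\qquad\int_{|x|>r_0+\delta}\big(e_n+(1+|x|^2)u_n\big)=o(\iota_n^2)\quad\text{for each }\delta>0 .
\end{equation}
By Poincar\'e's inequality, a subsequence of $w_n/\iota_n$ converges to some $w$, weakly in $H^1_{loc}(B_{r_0})$ and strongly in $L^2_{loc}(B_{r_0})$. On compact subsets of $B_{r_0}$ we have $e_n=\frac12(H+o(1))w_n^2$ and $u_n-v_n=(H+o(1))w_n$ uniformly. Hence $\int\bar u|\nabla w|^2\le1$ and $\int Hw^2<\infty$.

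We claim that nothing concentrates at the free boundary. Apply \eqref{hardy} with $\chi$ rising linearly from $0$ to $1$ on $[r_0-2\delta,r_0-\delta]$, and decreasing to $0$ on $[2r_0,3r_0]$. For large $n$ we have $p_n+|\psi_n|\le C\delta$ where $|r-r_0|\le2\delta$. By \eqref{ptw} and \eqref{contra},
\[
\limsup_{n\to\infty}\ \iota_n^{-2}\int_{|x|>r_0-\delta}e_n\le C\int_{r_0-2\delta<|x|<r_0-\delta}Hw^2+C\sqrt\delta .
\]
The right side tends to $0$ with $\delta$, which proves the claim. Using \eqref{ptw} and \eqref{contra} again, we deduce
\[
\iota_n^{-2}\int e_n\to\frac12\int Hw^2,\qquad\frac{u_n-v_n}{\iota_n}\to Hw\quad\text{in }L^2\cap L^1((1+|x|)dx).
\]
By \eqref{dual} and \eqref{loj}, $(z_n-\bar z)/\iota_n$ converges in $\mathcal X$ to the solution $(\zeta,\nu)$ of $J''(\bar z)(\zeta,\nu)=(Hw,-\int Hw)$. Thus $g:=H(w+\zeta-\nu)$ satisfies $-\Delta\zeta=g$ and $\int g=0$. It is the limit of $(u_n-\bar u)/\iota_n$ in $L^1((1+|x|)dx)$, so $\int xg=0$. Taylor's formula for $J$ gives
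\[
\frac{E_n}{\iota_n^2}\to\frac12\int Hw^2+\frac12\int Hw(\zeta-\nu)=\frac12\int gw=\frac12Q(g).
\]
So $\int gw=Q(g)\ge d$ by \eqref{contra}. But Lemma \ref{spec}(ii) gives $Q(g)^2<dQ(g)$, a contradiction.
\end{proof}

\section{Application to Non-radial Solutions}
From now on $u$ solves \eqref{pks} with $0<M\le M_c$. After a translation we assume $\bar x=0$.

\subsection{Preliminary estimates}
We use the following known results.

\begin{itemize}
\item[\textbf{(F1)}] \cite{bcl,brb} There is a unique global weak solution $u\in C([0,\infty);L^1)$ which is bounded on bounded time intervals. It satisfies $\F(u(t))+\int_s^t\I_0(u)\le\F(u(s))$ for $s\le t$, and $\frac d{dt}\int|x|^2u=2(d-2)\F(u)$.
\item[\textbf{(F2)}] \cite[Theorem A]{hz} Let $u\ge0$ be a bounded weak solution of $u_t=\Delta u^m+\nabla\cdot(ub)$ in $B_1\times(-1,0]$, with $b$ bounded. Then $u$ is H\"older continuous in $B_{1/2}\times(-1/4,0]$, with exponent and norm controlled by $d$ and the bounds on $u$ and $b$.
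\item[\textbf{(F3)}] (\cite[Section 4]{bcl}; see \cite{clls} for a quantitative form.) If $g_n\ge0$ have mass $M_c$, $\|g_n\|_m=\|U\|_m$ and $\F(g_n)\to0$, then suitable translates of $g_n$ converge to $U$ in $L^1$.
\item[\textbf{(F4)}] \cite[Theorem 2.2]{chvy}, in a special case. Let $V$ be radial with $V'(r)=r^{1-d}/\sigma_d+a\min\{r,L\}$, where $a,L>0$. A bounded, compactly supported $\nu\ge0$ with $\nu^m\in H^1$ and $\nabla\nu^m=-\nu\,\nabla V*\nu$ is radially decreasing up to a translation.
\item[\textbf{(F5)}] \cite{y} Let $u_0$ be radial, continuous and compactly supported, with $\nabla u_0^m\in L^2$. If $M=M_c$, then $u(t)$ converges uniformly to some $U_R$. If $M<M_c$, then $\mu(\tau)\to\mu_M$ in $W_2$.
\end{itemize}

By (F1) and \eqref{resc}, $\mu$ satisfies the same energy inequality with $(\E_1,\I_1)$ in place of $(\F,\I_0)$. By \cite[Theorem 8.3.1]{ags},
\begin{equation}\label{speed}
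M\,W_2(u(s),u(t))^2\le(t-s)\int_s^t\I_0(u),
\end{equation}
and likewise for $\mu$ with $\I_1$. Mollification shows that $\|g_1-g_2\|_\infty\le CW_2(g_1,g_2)^\gamma$ for densities in a bounded set of $C^\alpha$ with the same mass. We refer to this as \emph{interpolation}. The letter $\gamma$ denotes a positive constant which may change from line to line.

Finite moments are propagated, since $u$ and $\nabla\phi$ are bounded on bounded time intervals. We may therefore use test functions of the corresponding growth. If $\varphi$ is convex, symmetrizing the double integral gives $\int u\nabla\phi\cdot\nabla\varphi\le0$. In particular, for $\varrho>0$,
\begin{equation}\label{convex}
\int(|x|-\varrho)_+^2u(T)\le\int(|x|-\varrho)_+^2u_0+2d\int_0^T\!\!\int_{|x|>\varrho}u^m .
\end{equation}

Define $R(t)$ by $\int|x|^2u=m_2R^2$, and introduce the scale invariant quantities
\[
f=R^{d-2}\F(u),\qquad\D=R^{2d-2}\I_0(u).
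\]
By (F1) and \eqref{hls},
\begin{equation}\label{Rode}
m_2(R^d)'=d(d-2)f\ge0 .
\end{equation}
Since $(d-2)\F=-\int x\cdot j$, we have $(d-2)^2\F^2\le m_2R^2\I_0$. Therefore, in the sense of distributions,
\[
f'\le R^{d-2}\big(-\I_0+(d-2)^2\F^2/(m_2R^2)\big)\le0 .
\]
So $f$ is nonincreasing, and $R^d\le C(1+t)$.

The following $\varepsilon$-regularity lemma is in the spirit of \cite{su}. We prove it by a standard point selection argument, as in \cite{pqs}.

\begin{lemma}\label{eps}
There are $\varepsilon_0,\gamma,C>0$ depending only on $d$ with the following property. If $r^d\le t_0$ and $\int_{B(x_0,r)}u(t)\le\varepsilon\le\varepsilon_0$ for all $t\in[t_0-r^d,t_0]$, then $u(x_0,t_0)\le C\varepsilon^\gamma r^{-d}$.
\end{lemma}

\begin{proof}
By scaling and translation, assume the cylinder is $B_1\times[0,1]$. Let $\varrho=\min\{1-|x|,t^{1/d}\}$, and let $\varrho^du$ attain its maximum at $(x_1,t_1)$. Suppose this maximum exceeds some $\eta\in(0,1]$. Put $\ell=\frac14(\eta/u(x_1,t_1))^{1/d}$, so that $\ell\le\frac14\varrho(x_1,t_1)$. On $B(x_1,2\ell)\times[t_1-\ell^d,t_1]$ we have $\varrho\ge\frac12\varrho(x_1,t_1)$, and hence $u\le2^du(x_1,t_1)$.

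The solution $\ell^du(x_1+\ell x,t_1+\ell^dt)$ is thus at most $1$ on $B_2\times[-1,0]$, and it equals $4^{-d}\eta$ at the origin. Its mass is at most $M_c$, so its drift is bounded on $B_1\times[-1,0]$. By (F2), with H\"older exponent $\alpha$, its mass in $B_1$ at time $0$ is at least $c\eta^{1+d/\alpha}$. So $\varepsilon\ge c\eta^{1+d/\alpha}$, and the lemma follows.
\end{proof}

\begin{lemma}[Far field]\label{far}
For each $\eta>0$ there is $K$ such that for $t>0$ and $|x|\ge KR(t)$,
\[
u^{m-1}\le\eta\,\omega^{2-d},\qquad\Big|\nabla\phi+\frac M{\sigma_d}\frac x{|x|^d}\Big|\le\eta\,\omega^{1-d},\qquad\text{where }\omega=\min\{|x|,t^{1/d}\}.
\]
\end{lemma}

\begin{proof}
Since $R$ is nondecreasing, the mass outside $B_{|x|/4}$ is at most $CK^{-2}$ at all times up to $t$. Lemma \ref{eps} with $r=\omega/4$ gives $u\le CK^{-2\gamma}\omega^{-d}$ on $B(x,|x|/2)$. This proves the first bound. It also shows that the contribution of this ball to $\nabla\phi(x)$ is at most $CM^{1/d}(K^{-2\gamma}\omega^{-d})^{1-1/d}$.

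The mass outside $B(0,|x|/\sqrt K)$ is at most $m_2/K$. So the latter ball contributes $-Mx/(\sigma_d|x|^d)+O(K^{-1/2}|x|^{1-d})$, and the remaining region contributes $O(K^{-1}|x|^{1-d})$.
\end{proof}

\begin{proposition}\label{blowdown}
If $M<M_c$, then $\mu(\tau)$ is bounded in some $C^\alpha$ for large $\tau$, and $\mu(\tau)\to\mu_M$ in $L^1\cap L^\infty$. If $M=M_c$, then $f(t)\to0$.
\end{proposition}

\begin{proof}
Suppose first that $\limsup_{\tau\to\infty}\|\mu(\tau)\|_m<\infty$. For $M<M_c$ this holds by \eqref{hls} and the decay of $\E_1$. Small balls then carry uniformly small mass, so Lemma \ref{eps} and (F2) bound $\mu$ in $C^\alpha$. The second moments of $\mu$ are bounded, so the orbit for large $\tau$ is precompact in $L^1\cap L^\infty$.

Let $\nu=\lim\mu(\tau_n)$ with $\tau_n\to\infty$. Since $\int^\infty\I_1\,d\tau<\infty$, by \eqref{speed} we may move each $\tau_n$ by at most $1$ so that $\I_1(\mu(\tau_n))\to0$, without changing $\nu$. As $\|j\|_1^2\le M\I_1$, we get
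\[
\nabla\nu^m=\nu\,(\nabla\Gamma*\nu-y/d).
\]
The field $\nabla\Gamma*\nu$ is bounded. So if $\nu(y)>0$ with $|y|$ large, the pressure grows by at least $c|y|^2$ along the segment from $y$ towards $0$. Since $\nu$ is bounded, it must have compact support. It is also centered, so it satisfies the equation in (F4) with $a=1/(dM)$ and $L$ the diameter of its support. Hence $\nu$ is radial. Applying (F5) to the self-similar solution generated by $\nu$, we find $M<M_c$ and $\nu=\mu_M$.

Now let $M=M_c$, and suppose that $\lim f>0$. By \eqref{Rode}, the second moment of $\mu$ is bounded below. By the previous step, $\|\mu(\tau_n)\|_m\to\infty$ along some $\tau_n\to\infty$. As $\F(\mu)$ is bounded, (F3) and scaling show that $\mu(\tau_n)$ converges weakly to a Dirac mass, which is at the origin by centering.

On the other hand, take $\varrho=KT^{1/d}$ in \eqref{convex}, with $K$ large and $T\ge1$. For $t\le T$, the mass outside $B_\varrho$ is at most $CK^{-2}$, and $u^{m-1}\le t^{2/d-1}$ there by Lemma \ref{far}. So the right side of \eqref{convex} is at most $C+CK^{-2}T^{2/d}$. Thus $\limsup_\tau\int_{|y|>2K}|y|^2\mu\le CK^{-2}$. The second moment of $\mu(\tau_n)$ therefore tends to $0$, a contradiction.
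\end{proof}

\subsection{Convergence or spreading for critical mass}
In this subsection $M=M_c$, so $(R^d)'\to0$ and $R^d=o(t)$. We use the variable $s=|x|^d$, in which the far field transports mass inwards with constant speed $\beta$. Put $\L=\partial_t-\beta\partial_s$. Fix a smooth nondecreasing function $\chi_0$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For a parameter $K$, let
\[
S(t)=(KR(t))^d,\qquad\chi=\chi_0(s/S(t)),\qquad A(t)=\{S(t)\le s\le2S(t)\},\qquad\epsilon(t)=\int\chi u .
\]

\begin{lemma}[Transport of the tail]\label{tail}
Let $C_0\ge1$ and $0<\delta<1/2$, and set $\theta=(\beta t/(s+\beta t))^{1/d}$ and $\theta_\pm=1\mp\delta\theta$. For all large $K$ there are $t_0$ and $C$ with the following property. If $h(s,t)\ge0$ is smooth, $s|h_s|+s^2|h_{ss}|\le C_0h$, and $h,h_t$ are locally uniformly dominated by a finite moment of $u$, then for $t\ge t_0$
\[
\pm\frac d{dt}\int\theta_\pm\chi h\,u\le\int\chi\Big(\pm\theta_\pm\L h+\frac{\delta h}s\Big)u+C\int_{A(t)}\frac hs\,u .
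\]
\end{lemma}

\begin{proof}
Let $g=\theta_\pm\chi h$. Then $|x||\nabla g|+|x|^2|\Delta g|\le Ch$, with $C$ depending only on $C_0$ and $d$. By Lemma \ref{far},
\[
\frac d{dt}\int gu=\int\big(g_t+u^{m-1}\Delta g+\nabla\phi\cdot\nabla g\big)u=\int(\L g+\mathcal R)u,
\]
where $\mathcal R$ is supported in $\{s\ge S\}$ and
\[
|\mathcal R|\le C\eta\,h\,\omega^{1-d}|x|^{-1}\le C\eta\,h\Big(\frac1s+\frac\theta t\Big).
\]
Since $\L(s+\beta t)=0$, we have $\pm\L\theta_\pm=-\delta\theta/(dt)$. Choose $\eta$ with $C\eta\le\delta/d$, and then $K$ accordingly. Where $\chi=1$, the term containing $\L\theta_\pm$ absorbs $C\eta h\theta/t$.

Finally choose $t_0$ so that $2S\le t$ and $S'\le1$ for $t\ge t_0$. On $A(t)$ we then have $|\mathcal R|+h|\L\chi|\le Ch/s$.
\end{proof}

\begin{proposition}\label{profile}
The convergence \eqref{shape} holds, and $\tilde u(t):=R(t)^du(R(t)\,\cdot\,,t)$ is bounded in some $C^\alpha$ for large $t$.
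\end{proposition}

\begin{proof}
Define $\rho(t)$ by $\|u(t)\|_m=\|U_{\rho(t)}\|_m$. Half of the mass lies in $B_{CR}$, so $\rho\le CR$ by H\"older's inequality. Hence $\rho^{d-2}\F(u)\le Cf\to0$. By (F3) there are points $a(t)$ with
\begin{equation}\label{mod}
\|u(t)-U_{\rho(t)}(\cdot-a(t))\|_1\to0,
\end{equation}
and necessarily $|a|\le CR$. So for each large $K$, the mass in $A(t)$ tends to $0$.

We must show that the second moment is not carried by the tail. Let $b=\beta/(2d)$ and
\[
h=s^{2/d}\Big(\frac s{s+b(T-t)}\Big)^2,\qquad t\le T.
\]
Then $\L h\le(2b-2\beta/d)h/s=-\beta h/(ds)$. Apply Lemma \ref{tail} with the upper sign and $\delta$ small, so that the first term on its right side is nonpositive. On $A(t)$ we have
\[
h/s\le C\min\{(T-t)^{2/d-1},\,S(T)^{1+2/d}(T-t)^{-2}\},
\]
and the time integral of this bound is at most $CS(T)^{2/d}$. Therefore, for $t_0\le t_1<T$,
\[
\frac12\int_{s\ge2S(T)}|x|^2u(T)\le\int h(\cdot,t_1)u(t_1)+CK^2R(T)^2\sup_{t\ge t_1}\int_{A(t)}u .
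\]
The first term on the right tends to $0$ as $T\to\infty$, by dominated convergence. Letting $t_1\to\infty$ afterwards gives $\int_{|y|>2K}|y|^2\tilde u(T)\to0$.

So every weak limit of $\tilde u$ is centered and has second moment $m_2$. By \eqref{mod}, this forces $a/R\to0$ and $\rho/R\to1$. Hence $\tilde u\to U$ in $L^1((1+|y|^2)dy)$.

Since $(R^d)'\to0$, we have $R(t')/R(t)\to1$ uniformly for $|t'-t|\le2R(t)^d$. At these times, balls of radius $cR(t)$ carry mass at most $\varepsilon_0$, if $c$ is small and $t$ is large. Lemma \ref{eps} and (F2) now bound $\tilde u$ in $C^\alpha$, and uniform convergence follows.
\end{proof}

We can now apply Proposition \ref{edi}(a),(b) to $\tilde u$, whose energy and dissipation are $f$ and $\D$. Recall \eqref{Rode} and $d(d-2)\bar\lambda=\beta$. For each $\delta>0$, each large $K$ and almost every large $t$, we obtain
\begin{equation}\label{core}
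|m_2(R^d)'-\beta\epsilon|\le\delta\epsilon+C\D,\qquad\int_{A(t)}u\le C\D .
\end{equation}

\begin{theorem}\label{dich}
If $\int|x|^du_0<\infty$, then $R(t)$ has a finite limit. Otherwise \eqref{law} holds.
\end{theorem}

\begin{proof}
Let $\mathcal M(T)=\int\min\{s,\beta T\}u_0$, and fix a small $\delta>0$. Below, $O(\delta)$ involves a constant depending only on $d$. The constant in $O(1)$ may depend on everything except $T$. Set
\[
n=1/\delta,\qquad\sigma=\beta(T-t),\qquad h=(s^{-n}+\sigma^{-n})^{-1/n}.
\]
Then $2^{-\delta}\min\{s,\sigma\}\le h\le\min\{s,\sigma\}$, and the hypothesis of Lemma \ref{tail} holds with $C_0=n+2$. Writing $a=(h/s)^n\in[0,1]$, we have
\[
-\L h=\beta\big(a^{1+\delta}+(1-a)^{1+\delta}\big)\in[2^{-\delta}\beta,\beta].
\]
Choose $K$ and then $t_1$ so large that Lemma \ref{tail} and \eqref{core} apply for $t\ge t_1$. Integrating the lemma with both signs over $[t_1,T)$ gives
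\begin{equation}\label{flux}
\beta\int_{t_1}^T\epsilon\,dt=(1+O(\delta))\int\min\{s,\beta T\}\,u(t_1)+O(1)\Big(1+\int_{t_1}^T\D\,dt\Big).
\end{equation}

Next we replace $u(t_1)$ by $u_0$. The function $g=h(\cdot,0)$ satisfies $|x||\nabla g|+|x|^2|\Delta g|\le Cg\le C|x|^d$. So for each $\eta>0$ we have $|\nabla g|+|\Delta g|\le\eta g+C_\eta$, uniformly in $T$. As $u$ and $\nabla\phi$ are bounded on $[0,t_1]$, Gronwall's lemma with $\eta$ small gives
\[
\int\min\{s,\beta T\}\,u(t_1)=(1+O(\delta))\mathcal M(T)+O(1).
\]

Finally, the energy inequality, an integration by parts and $f\to0$ give
\[
\int_{t_1}^T\D\,dt\le R(t_1)^{2d-2}\F(u(t_1))+\frac{2d-2}d\int_{t_1}^T(R^d)'f\,dt=O(1)+o(R(T)^d).
\]
Integrating \eqref{core} and inserting \eqref{flux}, we arrive at
\[
(m_2+o(1))R(T)^d=(1+O(\delta))\mathcal M(T)+O(1)\qquad\text{as }T\to\infty .
\]
If $\mathcal M$ is bounded, then so is the monotone function $R$. Otherwise $\mathcal M(T)\to\infty$, and \eqref{law} follows because $\delta$ is arbitrary.
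\end{proof}

\begin{theorem}\label{rates}
If $\int|x|^ku_0<\infty$ with $k>d$, then $W_2(u(t),U_{R_\infty})=O(t^{-(k-d)/(2d)})$. If $u_0$ has compact support, then the supports of $u(t)$ stay bounded, and $u(t)\to U_{R_\infty}$ exponentially in $W_2$ and in $L^\infty$.
\end{theorem}

\begin{proof}
Now $R$ is bounded above and below, so $f$ and $\D$ are comparable to $\F$ and $\I_0$. Let $n=k/d-1$ and $h=s(s+\beta t)^n$, so that $\L h=-\beta h/s$. Lemma \ref{tail} and \eqref{core} give $\int_{t_1}^Tt^n\epsilon\le C+C\int_{t_1}^Tt^n\I_0$. By \eqref{core} and the energy inequality,
\[
\int_{t_1}^Tt^n\F\,dt\le C+C\int_{t_1}^Tt^n\I_0\,dt\le C+C\int_{t_1}^Tt^{n-1}\F\,dt .
\]
The last integrand is absorbed for large $t$, so $\int^\infty t^n\F\,dt<\infty$. By monotonicity, $\F=O(t^{-n-1})$. Summing \eqref{speed} over dyadic intervals gives the first assertion.

Let $u_0$ have compact support. Then all moments are finite. By interpolation, $u\le C_n(1+t)^{-n}$ outside $B_{R_\infty}$, for every $n$. We confine the support by a De Giorgi iteration. Take $\varrho>R_\infty$ with $\operatorname{supp}u_0\subset B_\varrho$, and let
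\[
\varrho_i=\varrho+1-2^{-i},\qquad a_i=\sup_{t\ge0}\int(|x|-\varrho_i)_+^2u(t).
\]
For $|x|>\varrho_{i+1}$, apply Lemma \ref{eps} with $r=\min\{2^{-i-2},t^{1/d}\}$ and $\varepsilon=4^{i+2}a_i$. This gives $u(x,t)\le C^{i+1}(1+1/t)a_i^\gamma$. (If $\varepsilon>\varepsilon_0$, the same bound holds because $u$ is bounded.) Take the geometric mean of this bound and the decay bound. Then \eqref{convex} gives, for $n$ large,
\[
a_{i+1}\le C^{i+1}a_i^{1+\gamma(m-1)/2}\int_0^\infty\big[(1+1/t)(1+t)^{-n}\big]^{(m-1)/2}dt\le C^{i+1}a_i^{1+\gamma(m-1)/2},
\]
with $C$ independent of $\varrho$. Also $a_0\le2d\int_0^\infty\int_{|x|>\varrho}u^m$, which tends to $0$ as $\varrho\to\infty$. For large $\varrho$ we conclude that $a_i\to0$. So $u$ vanishes outside $B_{\varrho+1}$ at all times.

Thus $\epsilon\equiv0$ for large $K$, and \eqref{core} gives $\F\le C\I_0$ for large $t$. Hence $\F$ decays exponentially. Summing \eqref{speed} over unit intervals and interpolating completes the proof.
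\end{proof}

\subsection{Optimal convergence rate for subcritical mass}
Let $M<M_c$, and write $E(\tau)=\E_1(\mu(\tau))-\E_1(\mu_M)$ and $\I(\tau)=\I_1(\mu(\tau))$. Theorem \ref{T2} is the following statement, read in the original variables.

\begin{theorem}\label{sub}
We have $W_2(\mu(\tau),\mu_M)=o(e^{-\tau/d})$ and $\|\mu(\tau)-\mu_M\|_\infty=O(e^{-\gamma\tau})$. If $\int|x|^ku_0<\infty$ for some $k>2$, then $W_2(\mu(\tau),\mu_M)=O(e^{-(1/d+\gamma)\tau})$.
\end{theorem}

\begin{proof}
By Proposition \ref{blowdown}, the results of Section 2 apply for large $\tau$. Proposition \ref{edi}(c) shows that $E$ decays exponentially. By \eqref{speed},
\begin{equation}\label{sum}
W_2(\mu(\tau),\mu_M)\le C\sum_{i\ge0}E(\tau+i)^{1/2},
\end{equation}
and interpolation gives $\|\mu-\mu_M\|_\infty=O(e^{-\gamma\tau})$.

Take $\Lambda>1/d$ and $r_1$ from Proposition \ref{gap}, and set $Y=\int(|y|-r_1)_+^2\mu$ and $Z=\int_{|y|>r_1}\mu^m$. For large $\tau$, Propositions \ref{gap} and \ref{edi}(c) give
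\begin{equation}\label{sys}
E'\le-2\Lambda E+CY,\qquad Z\le Ce^{-\gamma\tau}\I .
\end{equation}
Apply \eqref{convex} with $\varrho=r_1e^{\tau/d}$ and $T=e^\tau-1$:
\begin{equation}\label{Y}
e^{2\tau/d}Y(\tau)\le\int(|x|-\varrho)_+^2u_0+2d\int_0^T\!\!\int_{|x|>\varrho}u^m\le C+2d\int_0^\tau e^{2\tau'/d}Z(\tau')\,d\tau' .
\end{equation}
Suppose $E=O(e^{-a\tau})$ with $0<a\le2/d$. Then $\int_\tau^{\tau+1}Z=O(e^{-(a+\gamma)\tau})$. By \eqref{Y}, $Y=O(e^{-a'\tau})$ with $a'=\min\{a+\gamma/2,2/d\}$. Since $2\Lambda>2/d$, \eqref{sys} gives $E=O(e^{-a'\tau})$. After finitely many such steps, $E=O(e^{-2\tau/d})$.

It follows that
\[
\int_0^\infty\!\!\int_{|x|>r_1(1+t)^{1/d}}u^m\,dx\,dt=\int_0^\infty e^{2\tau/d}Z\,d\tau<\infty .
\]
By dominated convergence, the middle expression in \eqref{Y} tends to $0$. Hence $Y$, and then $E$, are $o(e^{-2\tau/d})$. Now \eqref{sum} gives the first assertion.

Suppose finally that the $k$-th moment is finite, with $k>2$. Fix $r_2\in(r_0,r_1)$ and let $Y_k=\int(|y|-r_2)_+^k\mu$, so that $Y\le CY_k$. The test function is convex, and Proposition \ref{edi}(c) gives $\int_{|y|>r_2}\mu\le C\I$. Therefore
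\[
Y_k'\le-\frac kdY_k+C\int_{|y|>r_2}(|y|-r_2)^{k-2}\mu^m\le-\Big(\frac kd-Ce^{-\gamma\tau}\Big)Y_k+Ce^{-\gamma\tau}\I .
\]
Since $\int_\tau^{\tau+1}\I=O(e^{-2\tau/d})$, we get $Y_k=O(e^{-a\tau})$ for some $a>2/d$. We conclude by \eqref{sys} and \eqref{sum}.
\end{proof}

\begin{remark}
\textup{The exponent $\gamma$ in Theorem \ref{sub} comes partly from a compactness argument and is not explicit. For radial, compactly supported data, \cite{y} gives the explicit rate $t^{-(d-1)/d}$, which we do not improve in that class. We also do not claim that the algebraic rate in Theorem \ref{rates} is optimal.}
\end{remark}

\end{document}
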